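\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{para}[subsection]{}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\sto}{\rightsquigarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\CH}{CH}

\begin{document}
\title{Cubic threefolds and minimal classes\\ in positive characteristic}
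\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in every positive characteristic, a very general cubic threefold is not stably rational, and no odd multiple of the minimal curve class is algebraic on a very general principally polarized abelian variety of dimension at least four.
\end{abstract}

\section*{Contents}

\noindent \S\ref{s:deg}. Degenerations attached to $K_5$ and $K_{3,3}$

\noindent \S\ref{s:av}. Averaging over a finite covering

\noindent \S\ref{s:comb}. A system of equations without solutions

\noindent \S\ref{s:main}. Odd integers do not factor through Jacobians

\noindent \S\ref{s:cubic}. Very general cubic threefolds are not stably rational

\noindent \S\ref{s:ppav}. Minimal classes

\renewcommand{\thefootnote}{\fnsymbol{footnote}}
\footnote[0]{Primary 14E08; Secondary 14C25, 14K10, 14G17}

\section*{Introduction}

A smooth cubic threefold is irrational. This is due to Clemens and Griffiths \cite{CG} over $\C$, to Murre \cite{Mu} in odd characteristic, and to Ciurca \cite{Ci} in characteristic two. Stable rationality is more delicate, since some smooth cubic threefolds are stably rational \cite{TZ}. Engel, de Gaay Fortman and Schreieder \cite{EGS} proved that a very general complex cubic threefold is not. They showed that the minimal curve class of its intermediate Jacobian is not algebraic, and applied a criterion of Voisin \cite{V}. The case of positive characteristic does not follow, because a variety can acquire new cycles under reduction modulo $p$. Voisin's criterion has been extended to characteristic $p$ in \cite{ACV}, and stable irrationality of very general hypersurfaces of degree at least four is now known in every characteristic \cite{Hot}, \cite{BBPZ}, \cite{LX}. As far as we know, the case of cubic threefolds has remained open for every $p>0$.

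In this article we settle it for all $p$, including $p=2$. We prove that a very general cubic threefold in characteristic $p$ has no decomposition of the diagonal, so that it is neither stably rational nor retract rational (Theorem \ref{t:cubic}). We also prove that every curve on a very general principally polarized abelian variety $(A,\Theta)$ of dimension $g\ge4$ in characteristic $p$ has degree divisible by $2g$ (Theorem \ref{t:ppav}). For odd $p$, this shows that the integral Tate conjecture fails for $A$. Only divisibility by $2$ is treated here. Over $\C$, divisibility by odd primes in larger dimensions is also known \cite{ES}.

We take from \cite{EGS} the idea of using a degeneration whose vanishing cycles form the graphic matroid of $K_5$ or $K_{3,3}$. We also take from it the idea of comparing the limits of a curve along the connected closed fiber of an alteration of the base. The way we derive a contradiction is different. We attach to the dual graphs of the limit curves an invariant modulo $2$, akin to the tropical Abel--Jacobi invariant of \cite{Z}, and average it over the components of the boundary. The average is provided by the affine Lefschetz theorem if $p\ne2$, and by the direct summand theorem if $p=2$. Its existence contradicts van Kampen's parity obstruction to planarity \cite{vK}.

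Sections \ref{s:deg}--\ref{s:comb} contain the preparations. In Section \ref{s:main}, we prove a general theorem on the degenerations above: multiplication by an odd integer never factors through a product of Jacobians. We apply it to cubic threefolds in Section \ref{s:cubic} and to minimal classes in Section \ref{s:ppav}.

\section{Degenerations attached to $K_5$ and $K_{3,3}$}\label{s:deg}

In this section, we define the degenerations to be studied and describe their toric parts.

\begin{para}\label{graph}
Let $\cK$ be one of the graphs $K_5$ and $K_{3,3}$, with vertex set $V$ and edge set $S$. Orient each edge $s$ from $s^-$ to $s^+$. We also regard $s$ as the set $\{s^-,s^+\}$. Both graphs have the following property.

\smallskip
$(*)$ The edges disjoint from a given edge $s$ form one circuit. It passes through all the vertices outside $s$, and each of these is adjacent to an end of $s$.
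\smallskip

Let $M=\Z^V$, with basis $(1_v)_{v\in V}$, and put $\mathbf 1=\sum_v1_v$. Let $L$ be the group of linear forms on $M$ which vanish at $\mathbf 1$. It is generated by the forms
$$x_s(y)=y(s^+)-y(s^-)\qquad(s\in S),$$
and the relations among them are the cycles of $\cK$. For $I\subset S$, put
$$L_I=L\cap\sum_{s\in I}\Q x_s,\qquad M_I=\{y\in M\mid x_s(y)=0\text{ for all }s\in I\}.$$
In subscripts we write $s$ for $\{s\}$ and $sr$ for $\{s,r\}$.
\end{para}

\begin{para}\label{base}
Let $k$ be an algebraically closed field. Let $\Lambda$ be either $k$ or, if $k$ has positive characteristic, the ring $W(k)$ of Witt vectors. Put
$$R=\Lambda[[t_s\ (s\in S)]],\qquad D=\Spec R,\qquad U=\Spec R[t_s^{-1}\ (s\in S)].$$
For a point $b$ of a scheme over $D$, let $I(b)=\{s\mid t_s(b)=0\}$.

Fix a prime $\ell$ invertible in $k$ and an isomorphism $\Z_\ell(1)\cong\Z_\ell$. Let $\chi_s\colon\pi_1(U)\to\Z_\ell$ be the Kummer character of $t_s$. For a semiabelian variety $H$ over a separably closed field, we regard the cocharacter group $X_*(H)=\Hom(\mathbb G_m,H)$ as a subgroup of the rational Tate module $V_\ell H$.
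\end{para}

\begin{para}\label{type}
Let $A$ be an abelian scheme over $U$. Suppose given an exact sequence
$$0\to L\otimes\Ql\to V_\ell A\to\Hom(L,\Ql)\to0,$$
with the last map written $\xi\mapsto\bar\xi$, such that the following holds.

\smallskip
(M) An element $\sigma\in\pi_1(U)$ acts on $V_\ell A$ as $1+\sum_s\chi_s(\sigma)N_s$, where $N_s\xi=\bar\xi(x_s)x_s$.
\smallskip

In particular, $L\otimes\Ql$ is a constant subsheaf of $V_\ell A$.

By a \emph{test trait} we mean a morphism $\Spec\cO\to D$ which sends the generic point into $U$, where $\cO$ is a strictly henselian discrete valuation ring. Let $w$ be the valuation and $I(\cO)=\{s\mid w(t_s)>0\}$. The inertia group acts unipotently, with logarithm $N=\sum_s w(t_s)N_s$. By positivity, $N$ has image $L_{I(\cO)}\otimes\Ql$ and kernel $\bigcap_{s\in I(\cO)}\Ker N_s$. By Grothendieck's theory (\cite{SGA7} IX, \S\S2--3), $A$ has semiabelian reduction $H$ over $\cO$, we have $V_\ell H=\Ker N$, and $X_*(H)\otimes\Ql$ is the image of $N$. We denote the subgroup $X_*(H)$ of $L\otimes\Ql$ by $\Xi(\cO)$. It is unchanged by extension of $\cO$.

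We say that $A$ is \emph{of type $\cK$} if, in addition to (M), we have $\Xi(\cO)=L$ for at least one test trait with $I(\cO)=S$.
\end{para}

\begin{para}
A \emph{model} of $A$ is a pair $(B,G)$, where $B$ is a normal integral scheme which is proper, surjective and generically finite over $D$, and $G$ is a semiabelian scheme over $B$ extending the pullback of $A$. Models exist by Gabber's lemma \cite{D}.

A \emph{specialization} $b\sto z$ of geometric points of $B$ is a lifting of $b$ to the strict localization $B_{(z)}$. It induces an injection $X_*(G_b)\to X_*(G_z)$ with torsion free cokernel, functorially in $G$ (\cite{FC} I, 2.9--2.10).
\end{para}

\begin{prop}\label{p:lattice}
Let $A$ be of type $\cK$.

$(1)$ For every test trait, $\Xi(\cO)=L_{I(\cO)}$.

$(2)$ For every model $(B,G)$ and every geometric point $b$ of $B$, we have $X_*(G_b)=L_{I(b)}$ and $V_\ell G_b=\bigcap_{s\in I(b)}\Ker N_s$. The specialization maps are the inclusions.

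$(3)$ If $\Lambda=W(k)$, the reduction of $A$ modulo $p$ is of type $\cK$.
\end{prop}

\begin{proof}
Fix a model. The torsion points of $G_b$ of $\ell$-power order extend uniquely over $B_{(b)}$. Hence $V_\ell G_b$ embeds in the space of sections of $V_\ell A$ over the connected scheme $B_{(b)}\times_DU$. Restrict these sections to a test trait lifted to $B$ and centered at $b$. We obtain the formula for $V_\ell G_b$. We also see that $X_*(G_b)$ is identified with a subgroup $\Xi(b)$ of $L\otimes\Ql$, equal to $\Xi(\cO)$ for every such trait. For $b\sto z$, the group $\Xi(b)$ is a saturated subgroup of $\Xi(z)$.

Let $Z=\{z\in B\mid I(z)=S\}$. The closed fiber of $B$ is connected, because $B$ is integral and proper over a complete local ring. It lies in $Z$ and meets every irreducible component of $Z$, so $Z$ is connected. The rank of $\Xi(z)$ is constant on $Z$, and therefore so is $\Xi(z)$. Every test trait lifts to $B$ after a finite extension. Thus $\Xi(z)=L$ on $Z$. Any $b$ specializes to a point of $Z$, so $\Xi(b)$ is a saturated subgroup of $L$ spanning $L_{I(b)}\otimes\Ql$. This proves (1) and (2), and (3) follows from (1).
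\end{proof}

The next proposition says that the abelian part of $G$ acquires no new endomorphisms in codimension two, in the form in which we need it.

\begin{prop}\label{p:scalar}
Let $\Lambda=k$, let $A$ be of type $\cK$, and let $(B,G)$ be a model. Let $b\in B$ be a point with $I(b)=\{s\}$ whose image $\mathfrak q\in D$ has height at most $2$. Let $\cO$ be a strictly henselian discrete valuation ring, and let $\Spec\cO\to B$ send the generic point to $b$ and the closed point $z$ into the closed fiber of $B$. Let $\bar G$ be the quotient of $G_\cO$ by the subtorus which extends the maximal torus of its generic fiber. Then every endomorphism of $\bar G$ acts on $X_*(\bar G_z)=L/L_s$ as a scalar.
\end{prop}

\begin{proof}
Put $\bar L=(L/L_s)\otimes\Ql$. The geometric generic fiber $E$ of $\bar G$ is the abelian quotient of $G_b$. Its Tate module $\Ker N_s/\Ql x_s$ is an extension of the dual of $\bar L$ by $\bar L$. The Galois group of $\kappa(b)$ acts on it by $1+\sum_{r\neq s}\chi_rN_r$.

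We claim that the image of this Galois group under $(\chi_r)_{r\ne s}$ has corank at most one. Since $\kappa(b)$ is finitely generated over $\kappa(\mathfrak q)$, we may replace it by $\kappa(\mathfrak q)$. The complete local domain $R/\mathfrak q$ has dimension $d\geq|S|-2$, and the $t_r$ generate its maximal ideal. Choose a $t_r$ which is nonzero in it and a height one prime of the normalization containing this $t_r$. Pass to the quotient and repeat. After $d$ steps we obtain a valuation $\kappa(\mathfrak q)^\times\to\Z^d$ under which $d$ of the $t_r$ have independent values. By Kummer theory, the image of $(\chi_r)_{r\neq s}$ has rank at least $d$. This proves the claim.

Let $e$ be an endomorphism of $\bar G$. It preserves $\bar L=V_\ell\bar G_z$. Let $\delta$ be its action on $\bar L$, and let $\delta'$ be the transpose of its action on $V_\ell E/\bar L$. Put
$$\omega(x)=\delta x\otimes x-x\otimes\delta'x\in\bar L\otimes\bar L\qquad(x\in\bar L).$$
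Since $e$ commutes with an open subgroup of the Galois group, the claim gives $\sum_{r\ne s}\lambda_r\omega(x_r)=0$ for all $(\lambda_r)$ in some hyperplane. Hence all the $\omega(x_r)$ lie in one line $\Ql\omega_0$, with $\omega_0\neq0$.

By $(*)$, there is a basis $(\varepsilon_i)_{i\in\Z/h}$ of $\bar L$, with $h=3$ or $4$, such that all the $\varepsilon_i$ and $\varepsilon_i-\varepsilon_{i+1}$ occur among the $\pm x_r$. Since $\omega$ is quadratic, it maps each plane $\Pi_i=\langle\varepsilon_i,\varepsilon_{i+1}\rangle$ into $\Ql\omega_0$. If $\omega(x)$ is a nonzero multiple of $\omega_0$, then $\omega_0$ vanishes in $(\bar L/\Ql x)^{\otimes2}$. This cannot happen for three independent vectors $x$: in a basis containing them, every coefficient of $\omega_0$ would vanish. If $\omega$ is not identically zero on $\Pi_i$, it is nonzero on a spanning subset of $\Pi_i$. Therefore $\omega$ vanishes identically on all but at most one of the planes.

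On each of these $h-1$ planes, every vector is an eigenvector of $\delta$, so $\delta$ is a scalar. The planes form a chain which contains every $\varepsilon_i$. Hence $\delta$ is a scalar.
\end{proof}

\section{Averaging over a finite covering}\label{s:av}

In this section, $\Lambda=k$. We construct an average modulo $2$ over the boundary components of a finite covering of $D$. The degree of the covering may be even.

\begin{para}\label{W}
Let $R'$ be a normal domain, finite over $R$ and containing $R$, and let $\pi\colon D'=\Spec R'\to D$. For a nonempty $I\subset S$, let $R_I$ and $R'_I$ be obtained by inverting the $t_s$ with $s\notin I$, and let $D_I$ and $D'_I$ be their spectra. Put
$$t_I=\prod_{s\in I}t_s,\qquad W_I=\Spec R'_I/(t_I)=D_I'\setminus\pi^{-1}(U).$$
For $I\subset J$, the set $W_I$ is open in $W_J$.
\end{para}

\begin{prop}\label{p:mu}
There are functions $\mu_I\colon\pi_0(W_I)\to\F_2$, for all nonempty $I\subset S$, with the following properties.

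{\rm(i)} $\sum_c\mu_I(c)=1$.

{\rm(ii)} If $I\subset J$ and $c'\in\pi_0(W_J)$, then $\mu_J(c')=\sum_{c\subset c'}\mu_I(c)$.
\end{prop}

\begin{proof}
Suppose first that $k$ has characteristic $2$. A regular local ring containing a field is a direct summand of every finite extension \cite{Ho}. Hence there is an $R$-linear map $\varpi\colon R'\to R$ with $\varpi(1)=1$. It induces maps $R'_I/(t_I)\to R_I/(t_I)$. Taking the constant term of a Laurent series gives a well defined map $R_I/(t_I)\to k$. Choose an additive map $k\to\F_2$ sending $1$ to $1$. Define $\mu_I(c)$ as the image of the idempotent of $c$ under the composite
$$R'_I/(t_I)\to R_I/(t_I)\to k\to\F_2.$$
These composites are additive, send $1$ to $1$, and are compatible with $R'_J/(t_J)\to R'_I/(t_I)$. This gives (i) and (ii).

Suppose now that the characteristic is not $2$. We may assume that $\pi$ is generically \'etale, because a purely inseparable extension does not change the topology. Put $n=|S|$. We use two facts on \'etale cohomology.

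(a) The cohomology of $U$ (resp.\ $D_I$) with coefficients in $\F_2$ is the exterior algebra on the Kummer classes of the $t_s$ with $s\in S$ (resp.\ $s\notin I$). This is absolute purity (\cite{ILO} XVI).

(b) Let $Y$ be an affine open subscheme of an excellent strictly local scheme of dimension $d$ on which $2$ is invertible. Then $H^i(Y,-)$ vanishes on constructible $\F_2$-sheaves for $i>d$. This is the affine Lefschetz theorem (\cite{ILO} XV).

By (a), the boundary map gives an isomorphism
\begin{equation}\label{e:loc}
\F_2=H^n(U,\F_2)\xrightarrow{\ \sim\ }H^{n+1}_{D_I\setminus U}(D_I,\F_2).
\end{equation}
Choose $0\neq f\in R$ such that $\pi$ is \'etale over $U_0=U[1/f]$. Let $\cF$ be the extension by zero of $\F_2$ from $\pi^{-1}(U_0)$ to $D'$. The trace $\pi_*\cF\to\F_2$ has as its image the extension by zero of $\F_2$ from $U_0$. By (b), its kernel has no $H^{n+1}$ on $U$. Also by (b), $H^n(U\setminus U_0,\F_2)=0$, since $\dim R/(f)<n$. Hence there is a class $\beta\in H^n(\pi^{-1}(U),\cF)$ whose trace is the nonzero element of $H^n(U,\F_2)$.

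Decompose the boundary of $\beta$ as
$$\sum_c\beta_c\in H^{n+1}_{W_I}(D_I',\cF)=\bigoplus_{c\in\pi_0(W_I)}H^{n+1}_c(D'_I,\cF).$$
Define $\mu_I(c)$ as the trace of $\beta_c$, regarded as an element of $\F_2$ by \eqref{e:loc}. Then (i) holds by the choice of $\beta$. Property (ii) holds because boundary maps and traces commute with restriction from $D_J$ to $D_I$.
\end{proof}

\begin{lem}\label{l:conn}
Let $B\to D'$ be a proper birational morphism with $B$ integral. Let $B_I^\circ$ be the set of points of $B$ whose image lies in $W_I$ and has height at most $2$ in $R'$. Then $B_I^\circ\to\pi_0(W_I)$ is surjective. Every function on $B_I^\circ$ which is invariant under specialization factors through $\pi_0(W_I)$.
\end{lem}

\begin{proof}
The generic points of $W_I$ have height one, which gives the surjectivity. The fibers of $B\to D'$ are connected, and specializations lift to $B$. So the function descends to the points of $W_I$ of height at most $2$, and is still invariant under specialization.

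Suppose that two irreducible components of $W_I$ meet at $\mathfrak r$. The completion of $R'_{\mathfrak r}$ is a domain, since $R'$ is excellent and normal. In a complete local domain, any two minimal primes over a nonzero element are joined by a chain of such primes in which neighbors lie in a common prime of height at most $2$. This is Grothendieck's connectedness theorem (\cite{SGA2} XIII, 2.1). Apply it to $t_I$ and contract the chain to $R'_{\mathfrak r}$. We find that the function takes the same value on the two components.
\end{proof}

\section{A system of equations without solutions}\label{s:comb}

In this section, we prove the combinatorial statement on which the main theorem rests.

\begin{prop}\label{p:comb}
There is no family of bilinear maps $n_s\colon L\times M_s\to\F_2$ $(s\in S)$ satisfying the following conditions.

{\rm(i)} $n_s(x_s,y)=y(s^+)$ for $y\in M_s$.

{\rm(ii)} $n_s(x_r,y)+n_r(x_s,y)=\sum_{v\in s\cap r}y(v)$ for $s\neq r$ and $y\in M_{sr}$.
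\end{prop}

We first prove a lemma.

\begin{lem}\label{l:alt}
Let $\mathcal H$ be $\cK$, or the graph $\cK-v$ obtained by deleting a vertex. Let $\omega(s,r)\in\F_2$ be a symmetric function of two edges of $\mathcal H$. Assume that $\omega(s,s)=0$, and that $\sum_{r\in c}\omega(s,r)=0$ for every circuit $c$ of $\mathcal H$. Then the sum of $\omega(s,r)$ over the unordered pairs of disjoint edges is zero.
\end{lem}

\begin{proof}
The assumptions say that $\omega$ is an alternating form on the space of boundaries of $\mathcal H$ modulo $2$. Extend it to an alternating form on the space of all $0$-chains. By linearity, we may assume that it is the wedge product of the coordinates of two distinct vertices $a$ and $a'$. The sum then counts the pairs of disjoint edges $s,r$ with $a\in s$ and $a'\in r$. This number is $6$ for $K_5$, $2$ for $K_4$, $4$ or $6$ for $K_{3,3}$, and $2$ or $6$ for $K_{2,3}$.
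\end{proof}

\begin{para}
We prove Proposition \ref{p:comb}. Assume that $(n_s)$ exists. Put $n(s,r)=n_s(x_r,\mathbf 1)$, and put $n^v(s,r)=n_s(x_r,1_v)$ for $v\notin s$. Below, $\sum'$ denotes a sum over unordered pairs of disjoint edges.

Order $V$. For $K_{3,3}$, place one of the two parts before the other. Let $\beta(s,r)$ be the number modulo $2$ of the pairs $(a,a')\in s\times r$ with $a<a'$. This is bilinear in the boundaries of $s$ and $r$. We have $\beta(s,s)=1$ and $\beta(s,r)+\beta(r,s)=|s\cap r|$. Hence Lemma \ref{l:alt} applies to $n+\beta$. For disjoint edges, $\beta(s,r)=1$ exactly when their ends interlace. There are $5$ such pairs in $K_5$ and $9$ in $K_{3,3}$. Therefore
\begin{equation}\label{e:vk}
{\sum}'n(s,r)={\sum}'\beta(s,r)=1.
\end{equation}

On the other hand, let $s$ and $r$ be disjoint. Apply (ii) to $y=\sum_{v\in s}1_v=\mathbf 1-\sum_{v\notin s}1_v$. We get
$$n(s,r)=\sum_{v\in r}n^v(s,r)+\sum_{v\in s}n^v(r,s)+\sum_{v\notin s\cup r}n^v(s,r).$$
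Sum this over the unordered disjoint pairs. For each $v$, the restriction of $n^v$ to $\cK-v$ satisfies the assumptions of Lemma \ref{l:alt}. So the last term contributes zero.

The first two terms contribute $\sum_v\sum n^v(s,r)$, where the inner sum is over the ordered disjoint pairs $(s,r)$ with $v\in r$. For fixed $s\not\ni v$, the edges $r$ disjoint from $s$ form a circuit, on which $n^v(s,r)$ sums to zero. We may therefore replace the condition $v\in r$ by $v\notin r$. The inner sum then runs over all the ordered disjoint pairs in $\cK-v$, and it vanishes by symmetry. Thus $\sum'n(s,r)=0$, contrary to \eqref{e:vk}. \qed
\end{para}

\section{Odd integers do not factor through Jacobians}\label{s:main}

Let $A$ be an abelian variety over an algebraically closed field. We say that an integer $m$ \emph{factors through Jacobians} on $A$ if multiplication by $m$ is a composite of homomorphisms $A\to J\to A$, where $J$ is a product of Jacobians of smooth projective curves. The aim of this section is the following theorem.

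\begin{thm}\label{t:main}
Let $\Lambda=k$, of any characteristic, and let $A$ be an abelian scheme over $U$ of type $\cK$. If $m$ factors through Jacobians on the geometric generic fiber of $A$, then $m$ is even.
\end{thm}

\begin{para}\label{setup}
Assume that $m$ is odd. Join the given curves in a chain and add at least one marked point, so as to get a stable pointed curve of compact type with Jacobian $J$. We can choose a model $(B,G)$ over which this curve extends to a stable pointed curve $\cC\to B$ (\cite{dJ} 2.24). Then $\cJ=\Pic^0_{\cC/B}$ is a semiabelian scheme (\cite{BLR} 9.4). After enlarging $B$, the two homomorphisms are defined over its function field. Since $B$ is normal, they extend (\cite{FC} I, 2.7) to
$$G\xrightarrow{\ \iota\ }\cJ\xrightarrow{\ \rho\ }G,\qquad\rho\iota=m.$$

For a geometric point $b$ of $B$, let $\Gamma_b$ be the dual graph of $\cC_b$. The first marked point gives it a base vertex. We orient its edges; nothing below depends on this choice. We have $X_*(\cJ_b)=H^1(\Gamma_b,\Z)$. A specialization $b\sto z$ gives a contraction $\Gamma_z\to\Gamma_b$, and the map on cocharacters is the pullback.

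Let $Z$ be the closed fiber of $B$, and let $z$ be a geometric point of $Z$. By Proposition \ref{p:lattice}, we have maps $\iota\colon L\to H^1(\Gamma_z,\Z)$ and $\rho\colon H^1(\Gamma_z,\Z)\to L$. For $y\in M$, define a $1$-cycle $\gamma_y$ on $\Gamma_z$ by
$$\sum_e\gamma_y(e)\alpha(e)=\rho([\alpha])(y)\qquad\text{for all $1$-cochains }\alpha.$$
If $\alpha$ represents $\iota x$, this sum is $mx(y)$. For a specialization $b\sto z$, the functoriality of $\iota$ and $\rho$ gives the following.

(1) If $x\in L_{I(b)}$, then $\iota x$ has a representative which vanishes on the contracted edges.

(2) If $y\in M_{I(b)}$, then $\gamma_y$ is supported on the contracted edges.
\end{para}

\begin{para}\label{framing}
Let $\tilde L_z$ be the group of pairs $(x,\alpha)$, where $x\in L$ and $\alpha$ is an integral $1$-cochain representing $\iota x$. Let $C_z$ be the group of integral $0$-cochains vanishing at the base vertex. The map $h\mapsto(0,dh)$ gives an exact sequence
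$$0\to C_z\to\tilde L_z\to L\to0.$$
For $y\in M$ and $x,x'\in L$, put
$$\tau_y(x,x')=\sum_{v\in V}y(v)\,x(1_v)\,x'(1_v).$$

A \emph{framing} at $z$ is a family of alternating bilinear forms $F_y\colon\tilde L_z\times\tilde L_z\to\Z/4$, depending linearly on $y\in M$, such that
\begin{align}
F_y((0,dh),(x,\alpha))&=\sum_e\gamma_y(e)\bigl(h(e^+)+h(e^-)\bigr)\alpha(e)\qquad(h\in C_z),\tag{F1}\\
F_y((x,\alpha),(x',\alpha'))&\equiv\sum_e\gamma_y(e)\alpha(e)\alpha'(e)+m\tau_y(x,x')\pmod2.\tag{F2}
\end{align}

Framings exist. Indeed, the right side of (F1) vanishes for $\alpha=dh$, because $\gamma_y$ is a cycle. The right side of (F2) is alternating modulo $2$, because on the diagonal each of its two terms is congruent to $mx(y)$. The two prescriptions agree modulo $2$ on $C_z\times\tilde L_z$. It remains to choose a complement of $C_z$ in $\tilde L_z$ and, for each $y=1_v$, an alternating lift of (F2) on it.

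The set $\cP_z$ of framings is therefore a torsor under the finite group $\Hom(M\otimes\bigwedge^2L,\,2\Z/4\Z)$. For a specialization $z\sto z'$ in $Z$, pullback of cochains gives $\tilde L_z\subset\tilde L_{z'}$. The cycles $\gamma_y$ have the same coefficients on the edges which are not contracted. Hence restriction gives a map $\cP_{z'}\to\cP_z$. It is a map of torsors, so it is bijective.
\end{para}

\begin{lem}\label{l:frame}
After replacing $B$ by a connected finite \'etale covering, we can choose framings at all the geometric points of $Z$, compatibly with specializations.
\end{lem}

\begin{proof}
Every geometric point $z_0$ of $Z$ has an \'etale neighborhood whose geometric points $z$ come with contractions $\Gamma_{z_0}\to\Gamma_z$, compatible with specializations. (One contracts the nodes whose smoothing parameters are nonzero at $z$.) These contractions identify each $\cP_z$ with $\cP_{z_0}$. The transition functions between two such neighborhoods are invariant under specialization, so they are locally constant. Thus the $\cP_z$ are the fibers of a finite \'etale covering of $Z$.

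Since $B$ is proper over the complete local ring $R$, this covering extends to $B$ (\cite{SGA1} X, 2.1). Replace $B$ by a connected component of the extension, and take the tautological section.
\end{proof}

\begin{para}\label{inv}
Fix such framings. Let $R'=\Gamma(B,\cO_B)$, and use the notation of Section \ref{s:av}. A prime of $R'$ has the same height as its image in $D$.

Let $b$ be a geometric point of $B$, and let $x\in L_{I(b)}$, $x'\in L$ and $y\in M_{I(b)}$. Choose a specialization $b\sto z$ with $z$ in $Z$. Choose representatives $\alpha$ of $\iota x$ and $\alpha'$ of $\iota x'$, with $\alpha$ vanishing on the contracted edges. By \ref{setup} (2), $\gamma_y$ and $\alpha$ have disjoint supports. So (F2) allows us to define
$$n_b(x,x',y)=\tfrac12\Bigl(F_y((x,\alpha),(x',\alpha'))+m\tau_y(x,x')\Bigr)\in\F_2.$$
By (F1) and the same disjointness, this does not depend on $\alpha'$. For fixed $\alpha$, it is bilinear in $x'$ and $y$.

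Let $E_s$ be the space of bilinear maps $L\times M_s\to\F_2$, modulo the map $(x',y)\mapsto x'(y)$.
\end{para}

\begin{prop}\label{p:inv}
$(1)$ If $x,x'\in L_{I(b)}$, then $n_b(x,x',y)$ is independent of all the choices. We have
$$n_b(x,x',y)+n_b(x',x,y)=\tau_y(x,x'),$$
and $n_b(x_s,x_s,y)=y(s^+)$ for $s\in I(b)$.

$(2)$ If $b$ lies over $B_s^\circ$, then the class of $n_b(x_s,-,-)$ in $E_s$ is independent of all the choices.

In both cases, the result depends only on the point of $B$ underlying $b$.
\end{prop}

\begin{proof}
First fix $b\sto z$. Let $P$ run over the connected subgraphs of $\Gamma_z$ which are the inverse images of the vertices of $\Gamma_b$. Two choices of $\alpha$ differ by $dh$, where $h\in C_z$ is constant on each $P$. By (F1), the two values of $n_b(x,x',y)$ differ by
\begin{equation}\label{e:change}
\sum_Ph(P)\sum_{e\in P}\gamma_y(e)\alpha'(e).
\end{equation}

In case (1), we may take $\alpha'$ to vanish on the contracted edges. Then \eqref{e:change} is zero. The two formulas follow because $F_y$ is alternating, $m$ is odd, and $\tau_y(x_s,x_s)=2y(s^+)$.

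In case (2), realize $b\sto z$ by a strictly henselian discrete valuation ring $\cO$, over whose fraction field the nodes of $\cC_b$ and their branches are rational. Normalizing $\cC_\cO$ along these nodes gives a disjoint union of curves $\cC_P$. The generic fiber of $\cC_P$ is smooth, and its closed fiber has dual graph $P$. The quotient of $\cJ_\cO$ by the subtorus extending the maximal torus of its generic fiber is $\bar\cJ=\prod_P\Pic^0(\cC_P)$. Let $\bar G$ be as in Proposition \ref{p:scalar}. The maps $\iota$ and $\rho$ induce $\bar\iota\colon\bar G\to\bar\cJ$ and $\bar\rho\colon\bar\cJ\to\bar G$. Let $\mathrm{pr}_P$ be the projector onto the factor of $\bar\cJ$ indexed by $P$. By that proposition, $\bar\rho\circ\mathrm{pr}_P\circ\bar\iota$ acts on $L/L_s$ as an integer $c_P$. Evaluating at $y\in M_s$, we get
$$\sum_{e\in P}\gamma_y(e)\alpha'(e)=c_P\,x'(y).$$
Hence \eqref{e:change} is a fixed multiple of $x'(y)$, as required.

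It remains to vary $b\sto z$. The value just obtained depends only on $z$ and the set of contracted edges. It is unchanged by a further specialization $z\sto z'$ in $Z$: pull back $\alpha$ and $\alpha'$, and use Lemma \ref{l:frame}. Let $T$ be the normalization of the closure of the image of $b$ in $B$, and let $T_0$ be its closed fiber. A specialization $b\sto z$ selects a branch of that closure at $z$, that is, a geometric point of $T_0$. The branch determines the contracted edges, which are the nodes whose smoothing parameters do not vanish identically on it. So our value is a function on $T_0$, invariant under specialization. Since $T$ is integral and proper over $R$, the scheme $T_0$ is connected, and the function is constant.
\end{proof}

\begin{para}
We finish the proof of Theorem \ref{t:main}. Proposition \ref{p:inv} (2) gives a function $\nu_s\colon B_s^\circ\to E_s$. For $r\ne s$ and $y\in M_{sr}$, define a function $\phi$ on $B^\circ_{sr}$ by
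$$\phi(b)=\begin{cases}n_b(x_s,x_r,y)&\text{if }s\in I(b),\\ n_b(x_r,x_s,y)+\tau_y(x_s,x_r)&\text{if }r\in I(b).\end{cases}$$
If $I(b)$ has one element, this is well defined by Proposition \ref{p:inv} (2), since $x_s(y)=x_r(y)=0$. If $I(b)=\{s,r\}$, both expressions are well defined and equal by Proposition \ref{p:inv} (1).

The functions $\nu_s$ and $\phi$ are invariant under specialization. In fact, for $b\sto b'\sto z$, a cochain on $\Gamma_z$ which vanishes on the edges contracted in $\Gamma_b$ also vanishes on those contracted in $\Gamma_{b'}$. So we can use the same cochains for $b$ and $b'$. By Lemma \ref{l:conn}, $\nu_s$ and $\phi$ are functions on $\pi_0(W_s)$ and $\pi_0(W_{sr})$, respectively.

Take the $\mu_I$ of Proposition \ref{p:mu}, and let $n_s\colon L\times M_s\to\F_2$ represent the class
$$\sum_{c\in\pi_0(W_s)}\mu_s(c)\,\nu_s(c)\in E_s.$$
Since the $\mu_s(c)$ add up to $1$, Proposition \ref{p:inv} (1) gives $n_s(x_s,y)=y(s^+)$. Applying Proposition \ref{p:mu} (ii) to $\{s\}\subset\{s,r\}$ and to $\{r\}\subset\{s,r\}$, we get
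$$n_s(x_r,y)=\sum_{c'\in\pi_0(W_{sr})}\mu_{sr}(c')\phi(c')=n_r(x_s,y)+\tau_y(x_s,x_r).$$
Finally, $\tau_y(x_s,x_r)\equiv\sum_{v\in s\cap r}y(v)$ modulo $2$. This contradicts Proposition \ref{p:comb}. \qed
\end{para}

\section{Very general cubic threefolds are not stably rational}\label{s:cubic}

Let $X$ be a smooth projective variety over an algebraically closed field, and let $N\geq1$. We say that $N\Delta_X$ \emph{decomposes} if
$$N\Delta_X=N(X\times\{o\})+\zeta\qquad\text{in }\CH(X\times X),$$
where $o$ is a point and $\zeta$ is supported on $X_1\times X$ for a closed subset $X_1\subsetneq X$. This property is unaffected by extension of algebraically closed fields. It is preserved by specialization in smooth projective families (\cite{Fu} 20.3). If $X$ is retract rational, in particular if it is stably rational, then $\Delta_X$ decomposes (\cite{CP} \S1).

Our main result is the following.

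\begin{thm}\label{t:cubic}
Let $\Omega$ be an algebraically closed field of characteristic $p>0$. Let $X$ be one of the following cubic threefolds over $\Omega$.

{\rm(i)} A cubic in $\mathbb P^4$ whose coefficients are algebraically independent over $\F_p$.

{\rm(ii)} The cubic in the hyperplane $u_1+u_2+u_3=w_1+w_2+w_3$ of $\mathbb P^5$ defined by
\begin{equation}\label{e:cubic}
u_1u_2u_3-c\,w_1w_2w_3+\sum_{i,j=1}^3a_{ij}u_i^2w_j=0,
\end{equation}
where $c\in\bar\F_p\setminus\{0,1\}$ and the nine $a_{ij}$ are algebraically independent over $\F_p$.

Then $X$ is smooth, and $N\Delta_X$ does not decompose for any odd $N$. In particular, $X$ is neither stably rational nor retract rational.
\end{thm}

If $\Omega$ is uncountable, (i) holds for a very general cubic threefold. We prove the theorem in \ref{pfcubic}, after two propositions.

\begin{para}\label{fano}
For a smooth cubic threefold $X$, let $F$ be its Fano surface of lines. The universal line gives maps $P_*\colon\CH_0(F)\to\CH_1(X)$ and $P^*\colon\CH_1(X)\to\CH^1(F)$. Their composite comes from a divisor class on $F\times F$, so it induces a homomorphism
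$$\theta\colon\Alb(F)\to\Pic^0(F).$$
We use the following known facts.

(1) In every characteristic, $F$ is a smooth connected projective surface with $h^1(\cO_F)=5$, and the Fano scheme of a family of smooth cubic threefolds is smooth over the base (\cite{AK} \S1, in particular (1.15)).

(2) Over $\C$, the universal line induces isomorphisms from $\Alb(F)$ to the intermediate Jacobian of $X$, and from the latter to $\Pic^0(F)$ (\cite{CG} Theorem 11.19 and duality).

Consider a family of smooth cubic threefolds over a regular connected base whose generic point has characteristic zero. By (1), (2) and semicontinuity, the Picard scheme of each Fano surface has dimension at least $5$ and tangent space of dimension $5$. So it is smooth of dimension $5$, and the $\Pic^0$ form an abelian scheme (\cite{Kl} 5.20). Now lift a cubic in characteristic $p$ to the Witt vectors. Its homomorphism $\theta$ is the specialization of an isomorphism between abelian schemes. Hence $\theta$ is an isomorphism in every characteristic. See also \cite{Ci} for intermediate Jacobians of cubics in characteristic two.
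\end{para}

The next proposition is a variant of Voisin's criterion (\cite{V}; cf.\ \cite{ACV}). We include the proof because we need it at the prime $2$ in characteristic $2$.

\begin{prop}\label{p:dec}
If $N\Delta_X$ decomposes, then $N^2$ factors through Jacobians on $\Pic^0(F)$.
\end{prop}

\begin{proof}
The first projection of each component of $\zeta$ lies in a surface which is regular at the generic point of that projection. Resolve these surfaces without changing their regular loci. We obtain a morphism $j\colon\Sigma\to X$ from a disjoint union of smooth projective surfaces, and a cycle $\tilde\zeta$ on $\Sigma\times X$ with $(j\times1)_*\tilde\zeta=\zeta$.

The correspondence $X\times\{o\}$ and its transpose act as zero on $\CH_1(X)$. Hence on this group we have $N=\tilde\zeta_*j^*$ and $N=j_*\tilde\zeta^*$. The map $j^*j_*$ is induced by $(j\times j)^*\Delta_X$, which is a $1$-cycle on $\Sigma\times\Sigma$. Normalizing its components, we can write $j^*j_*=\sum_in_i\psi_{i*}\varphi_i^*$, where $n_i\in\Z$ and $\varphi_i,\psi_i\colon C_i\to\Sigma$ are morphisms from smooth projective curves. Therefore
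$$N^2P^*P_*=\sum_in_i\,(P^*\tilde\zeta_*\psi_{i*})\circ(\varphi_i^*\tilde\zeta^*P_*).$$
Each of the two factors in the $i$-th term comes from a divisor class on $F\times C_i$. They induce homomorphisms $\Alb(F)\to\Pic^0(C_i)$ and $\Pic^0(C_i)\to\Pic^0(F)$. Thus $N^2\theta$ factors through $\prod_i\Pic^0(C_i)$, and $\theta$ is an isomorphism.
\end{proof}

\begin{para}\label{nodes}
Let $k=\bar\F_p$ and $\Lambda=W(k)$. Lift $c$ to $\Lambda$, and regard \eqref{e:cubic} as a family over $R=\Lambda[[a_{ij}]]$. Let $X_0$ be the fiber at $a=0$, over any field over $\Lambda$.

At a singular point of $X_0$, all the products $u_iu_{i'}$ $(i\neq i')$ and $cw_jw_{j'}$ $(j\ne j')$ have a common value. If this value is nonzero, the $u_i$ all equal some $u$ and the $w_j$ all equal some $w$. Then $u^2=cw^2$ and $u^3=cw^3$, which is impossible since $c\neq1$. So the singular points are the nine points $Q_{ij}$ where $u_i=w_j=1$ and the other coordinates vanish.

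In the chart $u_1=1$, the quadratic part of the equation at $Q_{11}$ is $u_2u_3-cw_2w_3$, and similarly at the other points. The Hessian is invertible, also when $p=2$. By Hensel's lemma, the equation \eqref{e:cubic} in the chart $u_i=1$ has a unique critical point over $R$ which reduces to $Q_{ij}$. Let $t_{ij}\in R$ be the critical value. Among the monomials $u_{i'}^2w_{j'}$, only $u_i^2w_j$ is nonzero at $Q_{ij}$. Hence $t_{ij}\equiv a_{ij}$ modulo terms of degree at least two.

Thus $R=\Lambda[[t_{ij}]]$, and the family is smooth over the open set $U$ where all the $t_{ij}$ are invertible. We regard $s=(i,j)$ as the edge of $K_{3,3}$ from the $i$-th vertex of one part to the $j$-th vertex of the other. Let $A$ be the abelian scheme $\Pic^0(F)$ over $U$.
\end{para}

For $c=1$, the fiber $X_0$ would be the Segre cubic, whose matroid was found by Gwena \cite{Gw} and used in \cite{EGS}. The following is the counterpart for nine nodes.

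\begin{prop}\label{p:K33}
The abelian scheme $A$ is of type $K_{3,3}$.
\end{prop}

\begin{proof}
Embed $\Lambda$ in $\C$, and let the isomorphism $\Z_\ell(1)\cong\Z_\ell$ be given by $\exp(2\pi i/\ell^n)$. The $t_s$ are algebraic power series, so they are holomorphic coordinates near $a=0$. By Abhyankar's lemma (\cite{SGA1} XIII, 5.3), $\pi_1(U)$ is topologically generated by the loops around the divisors $t_s=0$ in the complex polydisc. We can therefore compute over $\C$.

Let $X_t$ be a nearby smooth fiber. By \ref{fano} (2), $H_1(A_t,\Z)=H_3(X_t,\Z)$, which has rank $10$. The nine vanishing cycles $\delta_s$ are mutually orthogonal. The $s$-th loop acts by $\xi\mapsto\xi\pm(\xi\cdot\delta_s)\delta_s$, with a sign independent of $s$. We have an exact sequence
$$H_4(X_0,\Z)\to\Z^S\xrightarrow{(\delta_s)}H_3(X_t,\Z)\to H_3(X_0,\Z)\to0.$$
The first map sends a Weil divisor to its classes in the local class groups of the nodes, each of which is $\Z$. We show that $x_s\mapsto\delta_s$, for suitable signs of the $\delta_s$, identifies $L$ with a saturated subgroup of $H_3(X_t,\Z)$.

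The plane $\Pi_{ij}=\{u_i=w_j=0\}$ contains the four nodes $Q_{i'j'}$ with $i'\ne i$ and $j'\ne j$. At such a node, it generates the local class group. Its class changes sign if $i$ is replaced by the third index, and likewise for $j$. Let $\epsilon\colon\Z/3\to\{0,\pm1\}$ be the odd function with $\epsilon(1)=1$. For suitable signs of the $\delta_s$, the planes give the relations
$$\sum_{i',j'}\epsilon(i-i')\epsilon(j-j')\,\delta_{i'j'}=0.$$
These are the circuits of length four in $K_{3,3}$, which generate all the cycles. So $x_s\mapsto\delta_s$ is well defined on $L$.

For a nodal hypersurface of degree $d$ in $\mathbb P^4$, the rank of the group of vanishing cycles is the number of independent conditions which the nodes impose on forms of degree $2d-5$. This is the defect formula (see \cite{Cy}). Our nodes span $\mathbb P^4$, so the rank is $5$. Hence $L\to H_3(X_t,\Z)$ is injective.

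Let $\tilde X_0$ be the blowing up of the nodes, with exceptional divisor $E$. It is rational, by projection from a node. So $H_3(\tilde X_0,\Z)$ is torsion free \cite{AM}. The exact sequence
$$0=H_3(E,\Z)\to H_3(\tilde X_0,\Z)\to H_3(X_0,\Z)\to H_2(E,\Z)$$
shows that $H_3(X_0,\Z)$ is torsion free. Hence $L$ is saturated.

As $L$ is Lagrangian, the intersection form, taken with the appropriate sign, gives the exact sequence of \ref{type} and condition (M). Finally, restrict to the disc on which all the $t_s$ are equal. The cocharacter group of the limit torus is the saturation in $H_1(A_t,\Z)$ of the image of the logarithm of the monodromy. This is $L$.
\end{proof}

\begin{para}\label{pfcubic}
We prove Theorem \ref{t:cubic}. The cubics in (i) are smooth and specialize to those in (ii), so it suffices to treat (ii). We may assume that $\Omega$ is an algebraic closure of the fraction field of $k[[a_{ij}]]$. Then $X$ is smooth by \ref{nodes}. By Propositions \ref{p:K33} and \ref{p:lattice} (3), $\Pic^0(F)$ is the geometric generic fiber of an abelian scheme of type $K_{3,3}$ over $k[[t_s]][t_s^{-1}]$. If $N\Delta_X$ decomposes, then $N^2$ factors through Jacobians on it, by Proposition \ref{p:dec}. By Theorem \ref{t:main}, $N$ is even. \qed
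\end{para}

\section{Minimal classes}\label{s:ppav}

We now apply Theorem \ref{t:main} to $K_5$. Recall that the moduli space of principally polarized abelian varieties of dimension $g$ in characteristic $p$ is irreducible, and that its geometric $\ell$-adic monodromy group is $\mathrm{Sp}_{2g}(\Z_\ell)$ for $\ell\neq p$ (\cite{FC} IV, \S\S5--6). We call a principally polarized abelian variety over an algebraically closed field \emph{generic} if it lies over the generic point of this space. Over an uncountable field, a very general one is generic.

\begin{thm}\label{t:ppav}
Let $(A,\Theta)$ be generic of dimension $g\geq4$ in characteristic $p>0$. Let $2\le c\le g-1$ and $\ell\neq p$.

$(1)$ No odd integer factors through Jacobians on $A$.

$(2)$ For every curve $C\subset A$, the degree $C\cdot\Theta$ is divisible by $2g$.

$(3)$ If $m\in\Z$ and $m\Theta^c/c!\in H^{2c}(A,\Ql(c))$ is the class of an algebraic cycle with integer coefficients, then $m$ is even.

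$(4)$ If $p\ne2$, the integral Tate class $\Theta^c/c!\in H^{2c}(A,\Z_2(c))$ is not a $\Z_2$-linear combination of classes of algebraic cycles.
\end{thm}

\begin{proof}
(1) Let $\cK=K_5$, $\Lambda=\bar\F_p$ and $Y=\Hom(L,\Z)$. Apply Mumford's construction to the torus with character group $Y$ and the symmetric periods
$$q(y,y')=\prod_{s\in S}t_s^{\,x_s(y)x_s(y')}\qquad(y,y'\in Y).$$
It gives a semiabelian scheme over $R$ whose closed fiber is that torus, and whose generic fiber $A_1$ is a principally polarized abelian fourfold. The Tate module of $A_1$ is the extension of $Y\otimes\Z_\ell$ by $L\otimes\Z_\ell(1)$ defined by the Kummer classes of the periods (\cite{FC} III, \S7). So the scheme is abelian over $U$ and is of type $K_5$. By Theorem \ref{t:main}, no odd integer factors through Jacobians on $A_1$, over an algebraic closure of its field of definition.

The property that $m$ factors through Jacobians passes to direct factors. It is also preserved by specialization of abelian varieties. Indeed, take stable reductions of the curves and extend the two homomorphisms. On the closed fiber, the second one kills the torus, so it factors through the Jacobians of the normalized components. Since $A$ specializes to the product of $A_1$ and $g-4$ elliptic curves, (1) follows.

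(2) The monodromy shows that $\mathrm{End}(A)=\Z$. Let $f\colon J\to A$ be the homomorphism from the Jacobian of the normalization of $C$. Let $f^\dagger\colon A\to J$ be its dual with respect to the principal polarizations. Then $ff^\dagger$ is an integer $m$, which is even by (1). Its trace $2gm$ on the Tate module equals $2\,C\cdot\Theta$ \cite{Ma}.

(3) Put $g'=\max(4,c+1)$. Specialize $A$ to a product $A'\times A''$ in which $(A',\Theta')$ is generic of dimension $g'$, and restrict the cycle to $A'$. Intersecting with $\Theta'^{\,g'-1-c}$ gives a $1$-cycle of degree $mg'!/c!$. By (2), $m(g'-1)!/c!$ is even. Since $(g'-1)!/c!$ is $1$ or $3$, $m$ is even.

(4) The class of an algebraic cycle of codimension $c$ is fixed by an open subgroup of $\mathrm{Sp}_{2g}(\Z_2)$. So it equals $m\Theta^c/c!$ with $m\in\Z_2$. Intersecting with $\Theta^{g-c}$ shows that $m\in\Q$. Multiplying by the odd denominator of $m$ and applying (3), we get $m\in2\Z_2$.
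\end{proof}

\end{document}
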